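# Sharp well-posedness on the circle for Schrödinger maps and the renormalized cubic NLS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Schrödinger maps from the circle to the sphere are globally well-posed in $H^s$ for every $s>\frac12$, the full subcritical range. We also find all Sobolev spaces in which the renormalized cubic NLS on the circle is globally well-posed. The condition is $s>-\frac12$ in the defocusing case and $s\ge-\frac13$ in the focusing case. The main estimate sums Galilean boosts of the conserved quantities over all boosts, an idea of Oh and Wang.

## 1. Results

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, and let $\langle f\rangle$ be the mean of $f$. We study

$$\mathbf s_t=\partial_x(\mathbf s\times\mathbf s_x),\qquad \mathbf s(t):\mathbb T\to\mathbb S^2,\tag{SM}$$

$$iu_t+u_{xx}=2\nu\big(|u|^2-2\langle|u|^2\rangle\big)u,\tag{WNLS}$$

where $\nu=1$ is defocusing and $\nu=-1$ is focusing. Smooth solutions of (WNLS) are $u=e^{4i\mu t}q$, where $\mu=\nu\langle|q|^2\rangle$ and

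$$iq_t+q_{xx}=2\nu|q|^2q.\tag{NLS}$$

For all three equations, smooth data have unique global smooth solutions. As in [KV, HKV], an equation is *globally well-posed in $H^s$* if, for every $T$, the solution map on smooth data extends to a continuous map $H^s\to C([-T,T];H^s)$. Equivalently, smooth data converging in $H^s$ give solutions converging in $C([-T,T];H^s)$.

**Theorem A.** *(SM) is globally well-posed in $H^s(\mathbb T;\mathbb S^2)$ for every $s>\frac12$. The solutions satisfy (SM) in distributions.*

**Theorem B.**

1. *Defocusing (WNLS) is globally well-posed in $H^s(\mathbb T)$ for $s>-\frac12$.*
2. *Focusing (WNLS) is globally well-posed in $H^s(\mathbb T)$ for $s\ge-\frac13$.*
3. *Let $\nu=-1$, $-\frac12<s<-\frac13$ and $t_0\neq0$. For every smooth solution $u\ne0$ there are smooth solutions $u_j$ with $u_j(0)\to u(0)$ and $u_j(t_0)\to-u(t_0)$ in $H^s$.*

Norm inflation holds for (WNLS) when $s\le-\frac12$ [OW2], so Theorem B completes the classification. The flow of (SM) is discontinuous from the weak $H^{1/2}$ topology to distributions [JS, Theorem 2], so Theorem A fails for $s<\frac12$. We do not decide $s=\frac12$ for (SM). Uniqueness is asserted only among limits of smooth solutions.

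### Previous results

For (SM), weak solutions exist in $H^1$ [SSB], and well-posedness is known in $H^2$ and above [CSU, Mc, RRS]. Jerrard and Smets [JS] point out the gap between these results and the critical space $H^{1/2}$. The Hasimoto transform [Ha] links $H^1$ to the $L^2$ theory of NLS. I know of no earlier well-posedness theorem in $H^s(\mathbb T;\mathbb S^2)$ with $s<1$, and that range is the new content of Theorem A. Recent low-regularity results concern the line [BLTV] or higher-dimensional tori [TZ].

For (WNLS), Bourgain [Bo] proved global well-posedness for $s\ge0$. Below $L^2$ the following was known:

- Existence without uniqueness for $s>-\frac18$ [GO].
- A priori bounds for $s>-\frac12$ [KVZ].
- Local [GH] and global [OW1] well-posedness in $\mathcal FL^p$, $p<\infty$. These spaces contain no $H^s$ with $s<0$.
- An almost sure construction for defocusing white-noise data, in the recent preprint [De].

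On the line, both signs are well-posed for $s>-\frac12$ [HKV]. That proof uses local smoothing, which the circle lacks, and Theorem B(3) shows that the answer on the circle is different. The paper [OW1] does not consider (SM). It mentions the $H^s$ problem for (WNLS) as long-standing, but does not treat it.

### Method

Sections 5 and 6 prove convergence up to a time-dependent phase, which suffices for Theorem A. They use the commuting flows of Killip and Vişan [KV, HKV] in the spin gauge of Zakharov and Takhtajan [ZT].

Theorem B requires control of that phase. In Section 3, an identity of interaction Morawetz type expresses it through the derivative of a function $Z$ that is analytic in the spectral parameter. In Section 4 we extend $Z$ across the spectrum and bound $\bar\partial$ of the extension, box by box, using boosted conserved quantities. As in [OW1], we then sum over the boosts.

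## 2. Riccati variables

Fix $0<\sigma<\frac12$ and put $\tau=1-\sigma$. For $\kappa\ge1$ let

$$\|f\|_{s,\kappa}^2=\sum_k(\kappa^2+k^2)^s|\hat f(k)|^2,\qquad \varepsilon(q,\kappa)=\kappa^{\sigma-1/2}\|q\|_{-\sigma,\kappa}.$$

A set is precompact in $H^{-\sigma}$ exactly when $\|q\|_{-\sigma,\kappa}\to0$ uniformly on it as $\kappa\to\infty$.

Let $\|f\|_{M_\kappa}$ be the norm of multiplication by $f$ with respect to $\|\cdot\|_{\tau,\kappa}$. It is submultiplicative. By duality and interpolation it bounds multiplication in $\|\cdot\|_{s,\kappa}$ for $|s|\le\tau$, and so it dominates $\|f\|_\infty$. We use the standard estimates

$$\begin{gathered}\|f\|_{M_\kappa}\lesssim\kappa^{\sigma-1/2}\|f\|_{\tau,\kappa},\qquad \|f\|_{M_\kappa}\lesssim\|f\|_\infty+\kappa^{-1}\|f_x\|_\infty,\\ \|f^2\|_{\tau,\kappa}\lesssim\|f\|_\infty\|f\|_{\tau,\kappa},\qquad |\langle fg\rangle|\le\kappa^{2\sigma-1}\|f\|_{-\sigma,\kappa}\|g\|_{\tau,\kappa}.\end{gathered}\tag{1}$$

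We write $\partial^{-1}f$ for the mean-zero primitive of $f-\langle f\rangle$.

Put $r=\nu\bar q$, $J=\operatorname{diag}(1,-1)$, and

$$Q=\begin{pmatrix}0&q\\ r&0\end{pmatrix},\qquad U=-i\lambda J+Q,\qquad V=-2i\lambda^2J+2\lambda Q+iJ(Q_x-Q^2).$$

Equation (NLS) is the compatibility condition $U_t-V_x+[U,V]=0$ of the Lax pair $\psi_x=U\psi$, $\psi_t=V\psi$. The ratios $m=\psi_2/\psi_1$ and $n=\psi_1/\psi_2$ of solutions obey

$$m_x=r+2i\lambda m-qm^2,\qquad n_x=q-2i\lambda n-rn^2,\tag{2}$$

$$\begin{aligned}m_t&=2\lambda r-ir_x+(4i\lambda^2+2iqr)m-(2\lambda q+iq_x)m^2,\\ n_t&=2\lambda q+iq_x-(4i\lambda^2+2iqr)n-(2\lambda r-ir_x)n^2.\end{aligned}\tag{3}$$

Call $\lambda$ *regular* for a smooth $q$ if the monodromy matrix of $\psi_x=U\psi$ has distinct eigenvalues and (2) has periodic solutions with $|m|,|n|<1$. From now on $m,n$ denote these solutions, and

$$\rho=qm,\qquad a=\langle\rho\rangle.$$

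The vectors $(1,m)$ and $(n,1)$ span the two eigenlines, with eigenvalues $e^{\pm2\pi(a-i\lambda)}$. Hence $m,n$ are unique, analytic in $\lambda$, and smooth in $q$. Also $n(\lambda)=\nu\overline{m(\bar\lambda)}$. Averaging $\partial_x\log(1-\nu|m|^2)$ and $\partial_x\log(1-mn)$ gives

$$\operatorname{Re}a=2\nu\operatorname{Im}\lambda\,\Big\langle\frac{|m|^2}{1-\nu|m|^2}\Big\rangle,\qquad a(\bar\lambda)=-\overline{a(\lambda)}.\tag{4}$$

Call a path of smooth potentials *isospectral* if the trace of the monodromy is constant along it for each $\lambda$. The NLS flow conjugates the monodromy, so it is isospectral and transports the eigenlines. Thus, if $\lambda$ is regular at all times, $a$ is conserved and (3) holds. For a solution $\psi$ parallel to $(1,m)$,

$$\partial_x\log\psi_1=-i\lambda+\rho,\qquad\partial_t\log\psi_1=-2i\lambda^2+\gamma,\qquad\gamma:=-iqr+(2\lambda q+iq_x)m.$$

Cross-differentiating, and integrating $\langle q_xm\rangle$ by parts, we get

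$$\rho_t=\gamma_x,\qquad\langle\gamma\rangle=-2i\mu+4\lambda a+i\langle\rho^2\rangle.\tag{5}$$

**Boosts.** For $\ell\in\mathbb Z$, the function $q^\ell(x,t)=e^{i\ell x-i\ell^2t}q(x-2\ell t,t)$ also solves (NLS). By (2), $\lambda$ is regular for $q$ exactly when $\lambda-\ell/2$ is regular for $q^\ell$. The two densities $\rho$ then differ only by the translation.

**Lemma 1.** *(a) If $\nu=1$ and $q$ is smooth, every nonreal $\lambda$ is regular.*

*(b) Let $D_\kappa=\{|\operatorname{Im}\lambda|\ge\max(\kappa,|\operatorname{Re}\lambda|)\}$. There is $\varepsilon_0>0$ such that, if $\varepsilon=\varepsilon(q,\kappa)\le\varepsilon_0$ and $\lambda\in D_\kappa$, then (2) has solutions $m,n\in H^\tau$, Lipschitz in $q\in H^{-\sigma}$, with*

$$\|m\|_{\tau,\kappa}+\|n\|_{\tau,\kappa}\lesssim\|q\|_{-\sigma,\kappa},\qquad\|m\|_{M_\kappa}+\|n\|_{M_\kappa}\lesssim\varepsilon,$$

$$|a|\lesssim\varepsilon^2,\qquad\|\rho\|_{H^{-\sigma}}\lesssim\kappa^{1/2}\varepsilon^2.$$

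*If $q$ is smooth, such $\lambda$ are regular.*

*Proof.* (a) Where $|m|=1$, (2) gives $\partial_x|m|^2=-4\operatorname{Im}\lambda$. So the period map, or its inverse, is a Möbius map of the closed unit disc into the open disc. Its fixed point gives $m$, and the symmetry gives $n$. By (4), $\operatorname{Im}\lambda+\operatorname{Re}a\neq0$, so the eigenvalues are distinct.

(b) On $D_\kappa$ we have $|k\pm2\lambda|^2\gtrsim\kappa^2+k^2$. By (1), $m\mapsto(\partial-2i\lambda)^{-1}(r-qm^2)$ is a contraction on the ball $\|m\|_{\tau,\kappa}\le C\|q\|_{-\sigma,\kappa}$. The same argument gives $n$. The other bounds follow from (1) and $\|\rho\|_{H^{-\sigma}}\le\kappa^\sigma\|\rho\|_{-\sigma,\kappa}$. The eigenvalues are distinct since $|a|<|\operatorname{Im}\lambda|$. ∎

The next lemma is a form of the a priori bound of [KVZ].

**Lemma 2.** *There is $\varepsilon_1>0$ such that, along any isospectral path $q(b)$ with $\varepsilon(q(0),\kappa)\le\varepsilon_1$, we have $\varepsilon(q(b),\kappa)\le\varepsilon_0/2$ and $\|q(b)\|_{-\sigma,\kappa}\approx\|q(0)\|_{-\sigma,\kappa}$.*

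*Proof.* While $\varepsilon(q,\kappa)$ is small, the quantity

$$A=\nu\int_\kappa^\infty\operatorname{Re}a(iy)\,y^{-2\sigma}dy\approx\int_\kappa^\infty\|m(iy)\|_2^2\,y^{1-2\sigma}dy$$

is constant. If $m(iy)$ is replaced by $(\partial+2y)^{-1}r$, the last integral is comparable to $\|q\|_{-\sigma,\kappa}^2$. By Lemma 1,

$$\|m(iy)-(\partial+2y)^{-1}r\|_2\lesssim y^{-\tau}\varepsilon(q,y)^2\|q\|_{-\sigma,\kappa},$$

and $\varepsilon(q,y)\le(y/\kappa)^{\sigma-1/2}\varepsilon(q,\kappa)$. So the replacement changes the square root of the integral by $O(\varepsilon(q,\kappa)^2\|q\|_{-\sigma,\kappa})$. Hence $A\approx\|q\|^2_{-\sigma,\kappa}$, and a continuity argument finishes the proof. ∎

In particular, the potentials reached by isospectral paths from a precompact set of smooth data have compact closure $\mathcal K\subset H^{-\sigma}$. If the data stay away from $0$, then $0\notin\mathcal K$.

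## 3. Three identities

Let $q$ be a smooth solution of (NLS). All spectral parameters in this section are regular at all times. A subscript $1$ or $2$ means evaluation at $\lambda_1$ or $\lambda_2$, and $n=n(z)$. Define the following functions of $t$:

$$E(\lambda_1,\lambda_2)=\int_0^t\langle\rho_1\rho_2\rangle,\qquad E(\lambda)=E(\lambda,\lambda),\qquad\tilde E(z)=\int_0^t\langle(rn)^2\rangle,$$

$$Z(\lambda)=-\frac i2\int_0^t\big(\langle qr\rho\rangle-2\mu a-a\langle\rho^2\rangle\big).$$

The phase mentioned in the introduction is $2\operatorname{Re}E(i\kappa)$.

**First identity.** By (5),

$$\tfrac d{dt}\langle\rho_1\partial^{-1}\rho_2\rangle=\langle\rho_1\gamma_2-\rho_2\gamma_1\rangle+a_2\langle\gamma_1\rangle-a_1\langle\gamma_2\rangle.$$

Here $\rho_1\gamma_2-\rho_2\gamma_1=iqr(\rho_2-\rho_1)+2(\lambda_2-\lambda_1)\rho_1\rho_2$, and

$$a_2\langle\gamma_1\rangle-a_1\langle\gamma_2\rangle=-4(\lambda_2-\lambda_1)a_1a_2+i(a_2-a_1)\langle\rho_1^2+\rho_2^2\rangle-i\big[2\mu a+a\langle\rho^2\rangle\big]_{\lambda_1}^{\lambda_2}.$$

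Integration in time gives

$$\begin{aligned}Z_2-Z_1={}&(\lambda_2-\lambda_1)\big(E(\lambda_1,\lambda_2)-2ta_1a_2\big)\\&+\tfrac i2(a_2-a_1)(E_1+E_2)-\tfrac12\big[\langle\rho_1\partial^{-1}\rho_2\rangle\big]_0^t.\end{aligned}\tag{6}$$

The points $\lambda_1,\lambda_2$ may lie on opposite sides of the real axis.

**A general formula.** On functions of $(m_1,m_2,n)$ define, with sums over $p=1,2$,

$$e_k=z^k\partial_n-\sum\lambda_p^km_p^2\partial_{m_p},\qquad f_k=\sum\lambda_p^k\partial_{m_p}-z^kn^2\partial_n,$$

$$h_k=2i\Big(\sum\lambda_p^km_p\partial_{m_p}-z^kn\partial_n\Big).$$

Equations (2) and (3) say that

$$\partial_x=qe_0+rf_0+h_1,\qquad\partial_t=iq_xe_0-ir_xf_0+2qe_1+2rf_1+qrh_0+2h_2.$$

Also $[e_0,f_0]=-ih_0$. If $\Theta$ is holomorphic and $h_0\Theta=0$, integration by parts yields

$$\begin{aligned}\tfrac d{dt}\langle\Theta\rangle={}&\big\langle-iq^2e_0^2\Theta+ir^2f_0^2\Theta\big\rangle\\&+\big\langle q(2e_1-ih_1e_0)\Theta+r(2f_1+ih_1f_0)\Theta+2h_2\Theta\big\rangle.\end{aligned}\tag{7}$$

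**Second identity.** Take $\Theta=-\log(1-mn)$ with $m=m(\lambda)$. Then $e_0\Theta=m$ and $f_0\Theta=n$. The integrand in the second line of (7) is $2(\lambda+z)\Theta_x-2(\lambda-z)(qm-rn)\frac{mn}{1-mn}$. Therefore

$$E(\lambda)-\tilde E(z)=i\big[\langle\log(1-mn)\rangle\big]_0^t-2i(\lambda-z)\int_0^t\Big\langle(qm-rn)\frac{mn}{1-mn}\Big\rangle.\tag{8}$$

**Third identity.** Put $d=m_1-m_2$, $P=m_1+m_2$, $L=\log\frac{1-m_1n}{1-m_2n}$, and

$$\Theta=\cosh L-1+(L-\sinh L)P/d.$$

Since $L$ is divisible by $nd$, this function is holomorphic. It has the form $\sum_{k\ge2}n^k\Theta_k(m_1,m_2)$, where $\Theta_k$ is a homogeneous polynomial of degree $k$ with coefficients $O(C^k)$.

We have $f_0L=f_0d=0$ and $f_0P=2$, so $f_0^2\Theta=0$. Moreover,

$$e_0L=-d,\qquad e_0d=-Pd,\qquad e_0P=-\tfrac12(P^2+d^2),\qquad e_0^2(P/d)=0.$$

For functions $A(L),B(L)$ it follows that $e_0^2(A+BP/d)=(A''+B')d^2+(A'+B'')Pd$. Thus $e_0^2\Theta=d^2$. Writing $\mathcal R$ for the second line of (7), we obtain

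$$E_1+E_2-2E(\lambda_1,\lambda_2)=i\big[\langle\Theta\rangle\big]_0^t-i\int_0^t\mathcal R.\tag{9}$$

**Lemma 3.** *Let $|t|\le T$, let $\varepsilon=\sup_t\varepsilon(q(t),\kappa)$ be sufficiently small, and let $|\lambda_1|,|\lambda_2|\le5\kappa$. Put $\Delta=1+\kappa\varepsilon^4$ if $\lambda_1,\lambda_2\in D_\kappa$, and $\Delta=1+\kappa\varepsilon^2$ otherwise. Then*

$$|E(\lambda_1,\lambda_2)-E(i\kappa)|\lesssim_T\Delta,\tag{10}$$

$$|Z_2-Z_1-(\lambda_2-\lambda_1)E_1|\lesssim_T(1+|\lambda_2-\lambda_1|)\Delta+|a_2-a_1|(\Delta+|E_1|).\tag{11}$$

*Proof.* We first show that $\|m\|_{M_\kappa}\lesssim1$ for regular $\lambda$ with $|\lambda|\le5\kappa$. By (2), $m=m^\flat+m^\sharp$, where

$$m^\flat=(\kappa+2i\lambda)(\kappa+\partial)^{-1}m,\qquad m^\sharp=(\kappa+\partial)^{-1}(r-qm^2).$$

Since $|m|<1$, the functions $m^\flat$, $\kappa^{-1}m^\flat_x$ and $m^\sharp$ are uniformly bounded. By (1), $\|m^\flat\|_{M_\kappa}\lesssim1$ and $\|m^2\|_{M_\kappa}\lesssim1+\kappa^{\sigma-1/2}\|m^\sharp\|_{\tau,\kappa}$. Hence

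$$\|m^\sharp\|_{\tau,\kappa}\lesssim\|q\|_{-\sigma,\kappa}+\varepsilon\|m^\sharp\|_{\tau,\kappa}.$$

Absorbing the last term proves the claim.

So $\|m_p\|_{M_\kappa}\lesssim\beta$, where $\beta=\varepsilon$ in the first case of the lemma and $\beta=1$ in the second. In both cases $\Delta=1+\kappa\varepsilon^2\beta^2$.

Take $z=i\kappa$ in (8) and (9). The boundary terms are $O(1)$. The integrands are sums over $k\ge2$, with coefficients $O(C^k)$, of

$$\kappa\langle qm^kn^{k-1}\rangle,\qquad\kappa\langle rm^{k-1}n^k\rangle,\qquad\kappa^2\langle m^kn^k\rangle,$$

where each factor $m$ is $m_1$ or $m_2$. In the first two, estimate one factor $n$ in $\|\cdot\|_{\tau,\kappa}$ and the remaining factors $m,n$ in $M_\kappa$. In the third, use $\|n\|_2^2\lesssim\varepsilon^2/\kappa$. Each term is $O(\kappa\varepsilon^2\beta^2(C\varepsilon)^{k-2})$, so the series converge.

Therefore $E_1$, $E_2$, $E(\lambda_1,\lambda_2)$ and $E(i\kappa)$ all equal $\tilde E(i\kappa)+O(\Delta)$. This gives (10).

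Finally, $\|\rho_p\|_{H^{-\sigma}}\lesssim\kappa^{1/2}\varepsilon\beta$, so $|a_1a_2|+|\langle\rho_1\partial^{-1}\rho_2\rangle|\lesssim\Delta$. Now (11) follows from (6). ∎

## 4. Summing over boosts

**Proposition 4.** *Suppose $\nu=1$, or $\nu=-1$ and $\sigma=\frac13$. Let $\mathcal Q$ be a set of smooth data that is precompact in $H^{-\sigma}$. Then $E(i\kappa)\to0$ as $\kappa\to\infty$, uniformly for $|t|\le T$ and $q(0)\in\mathcal Q$.*

*Proof.* Let $\kappa\ge\kappa_1$, with $\kappa_1$ large. Constants may depend on $\sigma,T,\mathcal Q$, but not on $\kappa_1$. Put

$$c(\kappa)=\sup_{\mathcal Q}\|q(0)\|_{-\sigma,\kappa},\qquad\mathcal E=\sup_{y\ge\kappa_1,\ |t|\le T}|E(iy)|.$$

Then $c(\kappa)\to0$. For each smooth solution $\mathcal E$ is finite, because $|m|<1$.

**Step 1: boxes.** Define integers by $\ell_0=0$, $\ell_{j+1}=\ell_j+\lceil y_j\rceil$ for $j\ge0$, and $\ell_{-j}=-\ell_j$, where

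$$N_j=\kappa+|\ell_j|,\qquad y_j=\begin{cases}1,&\nu=1,\\ N_j^{2/3},&\nu=-1.\end{cases}$$

The intervals $I_j=(\ell_j/2-y_j,\ell_j/2+y_j)$ cover $\mathbb R$ with bounded overlap. If $I_j$ meets $I_k$, then $\frac34\le y_j/y_k\le\frac43$. Also

$$\sum_jy_jN_j^{-p}\lesssim_p\kappa^{1-p}\qquad(p>1).\tag{12}$$

For $\nu=-1$, put $\omega_j=\sup_t\varepsilon(q^{\ell_j}(t),y_j)$. We claim

$$\sum_j\omega_j^4\lesssim c(\kappa)^4.\tag{13}$$

At time $0$, Minkowski's inequality reduces this to

$$\sum_jy_j^{-2/3}(y_j+|k+\ell_j|)^{-4/3}\lesssim N^{-4/3},\qquad N=\kappa+|k|.$$

For indices with $N/4\le N_j\le4N$, both $y_j$ and the spacing of the $\ell_j$ are comparable to $N^{2/3}$. These contribute $O(N^{-4/3})$. For the other indices $|k+\ell_j|\gtrsim N$, and $\sum y_j^{-2/3}\lesssim1$ by (12). Thus every boost is small at time $0$, and Lemma 2 applied to each boost gives (13).

For either sign, Lemma 1 now shows that $\lambda$ is regular at all times if $\operatorname{Re}\lambda\in I_j$ and $|\operatorname{Im}\lambda|\ge y_j$. Put

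$$B_j=I_j+i[-4y_j,4y_j],\qquad\lambda_j=\ell_j/2+iy_j,\qquad L_j(\lambda)=Z(\lambda_j)+(\lambda-\lambda_j)E(\lambda_j).$$

Let $\delta_j$ be the supremum of $|Z-L_j|$ over $B_j\cap\{|\operatorname{Im}\lambda|\ge y_j\}$.

**Step 2: a Whitney extension.** Take a smooth partition of unity $\chi_j$ subordinate to the $I_j$, with $|\chi_j'|\lesssim1/y_j$. Take a smooth cutoff $\vartheta$ equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. Set

$$F_j=Z+\vartheta(\operatorname{Im}\lambda/y_j)(L_j-Z),\qquad F=\sum_j\chi_j(\operatorname{Re}\lambda)F_j,$$

where $F_j$ means $L_j$ for $|\operatorname{Im}\lambda|\le2y_j$. Then $F$ is smooth on $\mathbb C$ and equals $Z$ near $i\kappa$.

If $\operatorname{Re}\lambda\in I_j\cap I_k$, then $|F_j-F_k|\le\delta_j+\delta_k$. This is immediate when $|\operatorname{Im}\lambda|\ge\max(y_j,y_k)$. On the remaining vertical segment, $F_j-F_k=L_j-L_k$ is affine and so is bounded by its endpoint values. Since $\sum\chi_j'=0$, it follows that

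$$|\bar\partial F|\lesssim\sum_j\delta_jy_j^{-1}\mathbf 1_{B_j}.$$

For a fixed smooth solution, $Z$ and $E$ are bounded in $\lambda$, so $F=O(|\lambda|^{2/3})$ at infinity. Differentiate the Cauchy–Pompeiu formula on large discs; the boundary term tends to zero. Since $|\lambda-i\kappa|\gtrsim N_j$ on $B_j$, we get

$$|Z'(i\kappa)|=\frac1\pi\Big|\iint\frac{\bar\partial F}{(\lambda-i\kappa)^2}\Big|\lesssim\sum_j\frac{\delta_jy_j}{N_j^2}.\tag{14}$$

**Step 3: the sum.** By (10) at scale $N_j$, we have $|E(\lambda_j)|\lesssim\mathcal E+N_j^{2\sigma}$.

Suppose $\nu=-1$. A boost only shifts the spectral arguments of $a$, $E$ and $Z$. So we may apply (11) to $q^{\ell_j}$ at scale $y_j$, with $\Delta=1+y_j\omega_j^4$ and $|a|\lesssim1$. This gives

$$\delta_j\lesssim y_j^2\omega_j^4+y_j+\mathcal E.$$

Because $y_j^3=N_j^2$, estimates (12) and (13) bound the sum in (14) by a multiple of $c(\kappa)^4+\kappa^{-1/3}(1+\mathcal E)$.

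Suppose $\nu=1$. Consider the boosted conserved quantities $\alpha_j=\operatorname{Re}a(j/2+i)$. By (4), $\operatorname{Re}a$ is a nonnegative harmonic function in the upper half-plane. Harnack's inequality and the Poisson representation give, for $N\ge\kappa$,

$$\sum_{|j|\le N}\alpha_j\lesssim\int_{-N}^N\operatorname{Re}a(\xi+i)\,d\xi\lesssim N\operatorname{Re}a(i+iN)\lesssim N^{2\sigma}.$$

We also have $|a'|\le\operatorname{Re}a/\operatorname{Im}\lambda$ there, and $a(\bar\lambda)=a(\lambda)-2\operatorname{Re}a(\lambda)$. Hence $|a(\lambda)-a(\lambda_j)|\lesssim\alpha_j$ on both components of $B_j\cap\{|\operatorname{Im}\lambda|\ge1\}$. Estimate (11) at scale $N_j$ gives

$$\delta_j\lesssim N_j^{2\sigma}+\alpha_j(N_j^{2\sigma}+\mathcal E).$$

Summing over dyadic ranges of $N_j$ bounds the sum in (14) by a multiple of $\kappa^{2\sigma-1}(1+\mathcal E)$.

**Step 4: conclusion.** Letting $\lambda_2\to\lambda_1$ in (6) gives

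$$Z'=(1+ia')E-2ta^2-\tfrac12\big[\langle\rho\,\partial^{-1}\partial_\lambda\rho\rangle\big]_0^t.$$

Use Lemma 1(b) at scale $\kappa/2$ and Cauchy's estimate on $|\lambda-i\kappa|\le\kappa/4$. At $i\kappa$, they show that $a'$ and the last two terms are $O(\kappa^{2\sigma-1})$. Thus

$$|E(i\kappa)|\le Cc(\kappa)^4+C\kappa^{2\sigma-1}(1+\mathcal E)\qquad(\kappa\ge\kappa_1).$$

Choose $\kappa_1$ with $C\kappa_1^{2\sigma-1}\le\frac12$. Taking the supremum gives $\mathcal E\lesssim1$, and the proposition follows. ∎

## 5. Convergence in the spin gauge

In this section $\nu=\pm1$ and $0<\sigma<\frac12$ are arbitrary. Let $I=(0,4\pi)$.

**Proposition 5.** *Let $q_j$ be smooth solutions of (NLS) with $q_j(0)\to q_*$ in $H^{-\sigma}$, and let $\zeta_j$ converge in $\mathbb C$. Let $\Psi_j(x,t)\in SL_2(\mathbb C)$ solve the Lax pair of $q_j$ at $\lambda=\zeta_j$, with $\Psi_j(0,0)$ convergent. Assume that $q_*\ne0$ or that all $\Psi_j$ are unitary.*

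*Then the pairs $(q_j(t),\Psi_j(t))$, $|t|\le T$, lie in a compact subset of $H^{-\sigma}\times H^\tau(I)$. Moreover, $S_j=\Psi_j^{-1}J\Psi_j$ converges in $C([-T,T];H^\tau(I))$.*

*Proof.* Let $\mathcal K$ be the compact set attached to the data after Lemma 2.

**Step 1: the spatial equation.** For $q\in\mathcal K$ and a fixed large $z\in i\mathbb R$, the matrix

$$Y=\begin{pmatrix}1&n\\ m&1\end{pmatrix}\operatorname{diag}\Big(e^{\int_0^x(qm-iz)},\,e^{\int_0^x(rn+iz)}\Big)$$

solves $Y_x=U(z)Y$. It is invertible and depends continuously on $q$ in $H^\tau_{\rm loc}$. The substitution $\psi=Y\chi$ turns $\psi_x=U(\zeta)\psi$ into $\chi_x=-i(\zeta-z)Y^{-1}JY\chi$, which has continuous coefficients. So $\psi\in H^\tau(I)$ depends continuously on $(q,\zeta,\psi(0))$.

For traceless $X$ write $X[\psi]=\det(\psi,X\psi)$, and put $f=J[\psi]=-2\psi_1\psi_2$. Uniformly for $q\in\mathcal K$ and bounded $\zeta$,

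$$\|\partial_x(X[\psi])\|_{H^{-2}(I)}\lesssim\|X\|_{H^{-\tau}}|\psi(0)|^2.\tag{15}$$

If $0\notin\mathcal K$, we also have

$$|\psi(0)|^2\lesssim\|f\|_{H^{-2}(I)}.\tag{16}$$

Otherwise compactness gives a nonzero solution with $\psi_1\psi_2=0$ on $I$. Such a solution never vanishes, so one component is identically zero on $I$. The equation then forces $q=0$.

**Step 2: a commuting flow.** Let $\kappa$ be large. For $z=\pm i\kappa$, let

$$G(z)=\frac1{1-mn}\begin{pmatrix}1+mn&-2n\\ 2m&-1-mn\end{pmatrix}.$$

This matrix acts as $\pm1$ on the two eigenlines. Hence $G_x=[U(z),G]$, and $G_t=[V(z),G]$ along (NLS). Define a flow with time variable $b$, and a matrix $W$, by

$$Q_b=-\sum_{z=\pm i\kappa}z^3[J,G(z)],\qquad W(\lambda)=\sum_{z=\pm i\kappa}\frac{iz^3G(z)}{\lambda-z}.\tag{17}$$

The symmetry $n(z)=\nu\overline{m(\bar z)}$ shows that the flow preserves $r=\nu\bar q$.

We check that the variations of $U$ and $V$ in the direction (17) are

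$$\delta U=W_x+[W,U],\qquad\delta V=W_t+[W,V].\tag{18}$$

By linearity it suffices to treat $\delta Q=i[J,G]$ and $W=G/(\lambda-z)$. The right sides of (18) are then $i[J,G]$ and $2\lambda\,\delta Q-2G_x$. They equal the left sides because $(G_{11})_x=qG_{21}-rG_{12}$ gives $\delta\big(iJ(Q_x-Q^2)\big)=-2G_x$.

By Lemma 1, the vector field (17) is Lipschitz from a ball of $H^{-\sigma}$ into $H^\tau$. By (2) it gains one derivative at each higher regularity, so smooth data stay smooth. The first equation in (18) makes the flow isospectral. By Lemma 2 it is global for our data.

Let $q_j(t,b)$ be obtained by running (17) for time $b$ and then (NLS) for time $t$. It lies in $\mathcal K$. The variation (18) changes $U_t-V_x+[U,V]$ by its commutator with $W$, which is zero. So the vector field (17), evaluated along an NLS solution, solves the linearized NLS. The derivative $\partial_bq_j$ solves the same linear equation with the same value at $t=0$. Hence (17) holds for every $t$.

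Now (18) says that $\psi_x=U\psi$, $\psi_t=V\psi$ and $\psi_b=W\psi$ are compatible. Fix $c\in\mathbb C^2$ and extend $\psi_j=\Psi_jc$ to a solution of all three. Differentiating the compatibility conditions in $\lambda$ gives $[J,V]=i(V'_x+[V',U])$, and likewise for $W$. Thus $f_j=J[\psi_j]$ satisfies

$$\partial_tf_j=i\partial_x(V'[\psi_j]),\qquad\partial_bf_j=i\partial_x(W'[\psi_j]),\qquad V'=-4i\zeta_jJ+2Q.\tag{19}$$

**Step 3: the two flows are close.** On $\mathcal K$, Lemma 1 and (1) give

$$\|m_x\|_{H^{-\tau}}+\|qm^2\|_{H^{-\tau}}+\kappa\|mn\|_{L^1}\lesssim\kappa^{2\sigma-1}.$$

For the middle term, test against $\phi\in H^\tau$ and use $|\langle q\phi\,m^2\rangle|\le\|q\phi\|_{H^{-\sigma}}\|m^2\|_{H^\sigma}$. The same bound holds for $n_x$ and $rn^2$.

By (2), it follows that $zG(z)=zJ+iQ+O(\kappa^{2\sigma-1})$ in $H^{-\tau}$. Since $W'(\zeta)=-i\sum_z(1-\zeta/z)^{-2}zG(z)$, we obtain

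$$\|W'(\zeta_j)-V'(\zeta_j)\|_{H^{-\tau}}\lesssim\kappa^{2\sigma-1}.\tag{20}$$

**Step 4: convergence.** Consider the segment $b=0$, $|t|\le T$, and the segments from $(t,0)$ to $(0,t)$ in the $(t,b)$-plane. On all of them, $\psi_j|_{x=0}$ is bounded uniformly in $j$ and $\kappa$.

If $q_*\neq0$, this follows from (15), (16), (19), (20) and Gronwall's inequality. If instead $\Psi_j$ is unitary, then $U(\zeta_j)$ is anti-Hermitian. So $\zeta_j$ is real and $r_j=-\bar q_j$, which makes $V$ and $W$ anti-Hermitian and $|\psi_j|$ constant.

Integrating (19) along the segment from $(t,0)$ to $(0,t)$ gives

$$\sup_j\sup_{|t|\le T}\|f_j(t,0)-f_j(0,t)\|_{H^{-2}(I)}\lesssim\kappa^{2\sigma-1}.$$

For fixed $\kappa$ the flow (17) is Lipschitz, so $q_j(0,b)$ converges uniformly for $|b|\le T$. By the equation $\psi_b=W\psi$ at $x=0$ and Step 1, so does $f_j(0,b)$. Letting $\kappa\to\infty$ shows that $f_j(t,0)$ is Cauchy in $C([-T,T];H^{-2}(I))$.

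Step 1 gives the asserted compactness, which upgrades the convergence to $H^\tau(I)$. Finally, $f_j=\det(c,S_jc)$ determines $S_j$ by polarization. ∎

## 6. Proofs of well-posedness

### Proof of Theorem A

Identify $\mathbf s$ with the Hermitian matrix $S=-\mathbf s\cdot\boldsymbol\sigma$, where $\boldsymbol\sigma$ is the vector of Pauli matrices. Then (SM) reads $S_t=i\partial_x(SS_x)$.

Let smooth data $S_j^0$ converge in $H^s$, $s>\frac12$. Choose a smooth sphere-valued $S_*$ uniformly close to the limit. Circle bundles over $\mathbb T$ with structure group $U(1)$ are trivial, so $S_*=g_*^{-1}Jg_*$ for a smooth $g_*:\mathbb T\to SU(2)$. For large $j$ put

$$g_j=g_*\frac{1+S_*S_j^0}{|S_*+S_j^0|},$$

where the denominator is the length in $\mathbb R^3$. Then $g_j\in SU(2)$, $g_j^{-1}Jg_j=S_j^0$, and $g_j$ converges in $H^s$.

Let $i\alpha_jJ$ be the diagonal part of $(\partial_xg_j)g_j^{-1}$, and put $\Psi_j^0=e^{-i(\partial^{-1}\alpha_j)J}g_j$. This periodic matrix solves $\Psi_x=U(\zeta_j)\Psi$ with $\zeta_j=-\langle\alpha_j\rangle\in\mathbb R$ and a smooth focusing potential $q_j(0)$. The $\zeta_j$ converge, and the $q_j(0)$ converge in $H^{s-1}$.

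Evolve $q_j$ by (NLS) and $\Psi_j$ by $\Psi_t=V\Psi$. Then $\Psi_j$ stays periodic and unitary. For $S=\Psi^{-1}J\Psi$ we have $SS_x=2\Psi^{-1}Q\Psi$, so (19) gives

$$\partial_tS_j=4\zeta_j\partial_xS_j+i\partial_x(S_j\partial_xS_j).$$

Thus $S_j(x-4\zeta_jt,t)$ is the smooth solution of (SM) with data $S_j^0$.

If $s<1$, Proposition 5 with $\tau=s$ shows that these solutions converge in $C([-T,T];H^s)$. If $s\ge1$, apply it with $\tau=\frac34$. By Bourgain's theorem, the $q_j(t)$ lie in a compact subset of $H^{s-1}$. Iterating $\Psi_x=U\Psi$ places the $\Psi_j(t)$ in a compact subset of $H^s$, which upgrades the convergence.

The product $H^s\times H^{s-1}\to H^{s-1}$ is continuous, so the limit solves (SM) in distributions. ∎

### Well-posedness up to a phase

**Proposition 6.** *Let $\nu=\pm1$ and $0<\sigma<\frac12$. Let $u_j=e^{4i\mu_jt}q_j$ be smooth solutions of (WNLS) with $u_j(0)\to q_*\ne0$ in $H^{-\sigma}$. Fix $\kappa$ with $\varepsilon(u_j(0),\kappa)\le\varepsilon_1$ for all $j$, and put $\theta_j(t)=\operatorname{Re}E_j(i\kappa)$. Then $v_j=e^{-2i\theta_j}u_j$ converges in $C([-T,T];H^{-\sigma})$. The limit depends only on $q_*$ and $\kappa$.*

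*Proof.* Apply Proposition 5 with $\zeta_j=i\kappa$ and

$$\Psi_j(0,0)=\begin{pmatrix}1&0\\ m_j(0,0)&1\end{pmatrix}.$$

The matrix $\hat\Psi_j=e^{i(2\mu_jt-\theta_j)J}\Psi_j$ solves the spatial equation with potential $v_j$ and gives the same $S_j$. The pairs $(v_j(t),\hat\Psi_j(t))$ have compact closure.

On this closure the first column is parallel to $(1,m)$, so $\Psi_{11}$ never vanishes. Hence

$$\Lambda(\Psi)=\exp\Big(\frac i{2\pi}\int_0^{2\pi}\arg\Psi_{11}\,dx\Big)$$

is continuous there, and it does not depend on the choice of continuous branch. By (5),

$$\Lambda(\hat\Psi_j(t))=\Lambda(\Psi_j(0))\exp\big(it(2\kappa^2+4\kappa\operatorname{Re}a_j(i\kappa))\big),$$

which converges uniformly in $t$.

Suppose $v_j$ is not Cauchy. Compactness then gives two limit pairs $(v,\Psi)$ and $(\tilde v,\tilde\Psi)$ with $v\ne\tilde v$, but with the same $S$ and the same $\Lambda$. Since $S$ is the same, $\tilde\Psi\Psi^{-1}=\operatorname{diag}(d,d^{-1})$. The spatial equations show that $d$ is constant, $\tilde v=d^2v$, and $\overline{\tilde v}=d^{-2}\bar v$.

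As $v\neq0$, we get $|d|=1$. Equality of $\Lambda$ then gives $d=1$, a contradiction. Interlacing two sequences shows that the limit depends only on $q_*$ and $\kappa$. ∎

### Proof of Theorem B(1) and (2)

By [Bo] we may assume $s=-\sigma<0$. Let smooth data converge in $H^s$. If the limit is zero, Lemma 2 shows that the solutions tend to zero. Otherwise, by Proposition 6, it suffices to show that $E_j(i\kappa)$ is uniformly Cauchy on $[-T,T]$.

Fix $y>\kappa$. Apply (8) with $z=iy$, first for $\lambda=i\kappa$ and then for $\lambda=iy$. This expresses $E_j(i\kappa)-E_j(iy)$ through functionals of $q_j(t)$ that are continuous on $\mathcal K$ and invariant under constant phase rotations. By Proposition 6, this difference converges uniformly in $t$.

By Proposition 4, $\sup_{j,t}|E_j(iy)|\to0$ as $y\to\infty$. In the focusing case we use here that $H^s\subset H^{-1/3}$. Hence $E_j(i\kappa)$ is uniformly Cauchy. ∎

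## 7. Proof of Theorem B(3)

We show that a fast, concentrated bump shifts the phase of the whole solution. A phase shift is also the mechanism in Molinet's ill-posedness theorem for the unrenormalized equation [Mo].

Let $\nu=-1$, $\sigma=-s\in(\frac13,\frac12)$, and $v=u(0)$. Choose a real $\phi\in C_c^\infty(-1,1)$ with $\int\phi'^2<\int\phi^4$. For integers $\xi\to\infty$ put

$$w=\eta\,\phi(\eta x)e^{i\xi x},\qquad\eta^3=K\xi^2,$$

where $K$ is a large constant. Then $\|w\|_{H^{-\sigma}}^2\lesssim\eta\xi^{-2\sigma}+o(1)\to0$. Let $q$ solve (NLS) with data $v+w$. All estimates below are for sufficiently large $\xi$.

**Step 1: the bump stays concentrated.** Put $Dq=q_x-i\xi q$. By conservation of mass, momentum and energy, $\|Dq\|_2^2-\|q\|_4^4$ is constant. Its value is $-c\eta^3+O_v(\xi^2)$, which is at most $-c\eta^3/2$ when $K$ is large. The Gagliardo–Nirenberg inequality for $e^{-i\xi x}q$ then gives, at all times,

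$$\|q\|_2^2\approx\eta,\qquad\|q\|_4^4\approx\eta^3,\qquad\|Dq\|_2\lesssim\eta^{3/2},\qquad\|q\|_\infty\lesssim\eta,$$

with constants independent of $K$.

**Step 2: $\tilde E$ is large.** Let $y=L\eta$, with $L$ a large constant, and let $n=n(iy)$. Lemma 1 gives $\|n\|_\infty=o(1)$. Write $n=n_0+n_1$ with $n_0=q/(i\xi-2y)$. By (2),

$$(\partial-2y)n_1=-\frac{Dq}{i\xi-2y}-rn^2.$$

We have $\|rn_0\|_2\lesssim K^{1/2}$ and $\|rn_1\|_2\lesssim\eta\|n_1\|_2$. Absorbing the contribution of $rn_1n$ gives

$$y\|n_1\|_2+\|\partial_xn_1\|_2\lesssim K^{1/2},\qquad\|rn_1\|_2\lesssim K^{1/2}/L.$$

Consequently, for $L$ large,

$$\operatorname{Re}\langle(rn)^2\rangle=-(1+o(1))\,\xi^{-2}\langle|q|^4\rangle+O(K/L)\le-c_1K,$$

with $c_1>0$ independent of $K$. Fix $L$, and then $K$, so that $|\operatorname{Re}\tilde E(iy)|\ge5$ at time $t_0$.

**Step 3: transfer to a fixed spectral parameter.** Constants may now depend on $K,L,t_0$, so $\xi\approx\eta^{3/2}$ and $y\approx\eta$. Let $\kappa$ be large and independent of $\xi$. Put $m=m(i\kappa)$ and $\beta=\kappa^{\sigma-1/2}$. With constants independent of $\kappa$,

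$$\|m\|_\infty\lesssim\beta,\quad\|m_x\|_2\lesssim\eta^{1/2},\quad\|n\|_2\lesssim\eta^{-1},\quad\|rn\|_2\lesssim1,\quad\|n_1\|_\infty\lesssim\eta^{-1/2}.$$

The last mean in (8) equals $\langle qm^2n\rangle+O(\beta\langle|q||n|^2\rangle)$, and the error is $O(\beta/\eta)$. Integration by parts gives

$$i\xi\langle qm^2n_1\rangle=-\langle(Dq)m^2n_1\rangle-\langle q\,(m^2n_1)_x\rangle=O(\beta\eta^{1/2}),$$

$$i\xi\langle q^2m^2\rangle=-\langle q(Dq)m^2\rangle-\langle q^2mm_x\rangle=O(\beta\eta^2).$$

Thus $\langle qm^2n\rangle=O(\beta/\eta)$, and (8) yields $|E(i\kappa)-\tilde E(iy)|\lesssim\beta$ at time $t_0$.

**Step 4: choosing the amplitude.** For $\alpha\in[0,1]$, let $\theta(\alpha)$ be $\operatorname{Re}E(i\kappa)$ at time $t_0$ for the data $v+\alpha w$. It is continuous in $\alpha$, and $|\theta(0)|\lesssim\beta^2$. Fix $\kappa$ so large that $|\theta(0)|\le1$ and $|\theta(1)|\ge4$ for all large $\xi$. Then some $\alpha_\xi\in[0,1]$ satisfies

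$$|\theta(\alpha_\xi)-\theta(0)|=\pi/2.$$

Let $u_\xi$ solve (WNLS) with data $v+\alpha_\xi w$. These data tend to $v$ in $H^s$. Proposition 6, compared with the constant sequence $v$, gives

$$e^{-2i\theta(\alpha_\xi)}u_\xi(t_0)\to e^{-2i\theta(0)}u(t_0).$$

Hence $u_\xi(t_0)\to-u(t_0)$ in $H^s$. ∎
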